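\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}

\title{Transcendental Automorphisms of Open Rational Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Blow up the plane at nine points of a smooth cubic with non-torsion sum, and remove the cubic. We show that the resulting surface has a non-algebraic holomorphic automorphism exactly when the period of the cubic and the elliptic logarithms of the points generate a cubic number field. These automorphisms contract the surface onto a compact set, on which the entropy is the logarithm of a cubic Pisot unit, and they need not have any periodic curve or foliation.
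\end{abstract}

\maketitle

\section{Introduction}

Let \(\Gamma=\Z+\Z\tau\) be a lattice, and embed \(C=\C/\Gamma\) as a plane cubic with a flex at the origin. Given \(p_1,\ldots,p_9\in\C\), let \(S\) be obtained from \(\P^2\) by successively blowing up the corresponding points of \(C\). We write \(C\) also for the strict transform, and set \(U=S\setminus C\). If \(p_1+\cdots+p_9\) is a torsion point, then \(U\) is elliptically fibered over \(\C\), and flowing along the fibers gives an infinite-dimensional group of holomorphic automorphisms. We assume throughout that the sum is \emph{not} torsion, so that this source of automorphisms is absent.

The analytic geometry of \(U\) is still much richer than its algebraic geometry. Arnold showed that for almost every configuration, \(C\) has a holomorphic tubular neighborhood~\cite{arnold}. Koike and Uehara used these neighborhoods to glue K3 surfaces, and asked whether the complement of the largest one has volume zero~\cite[\S 2]{ku}. Abasheva and D\'eev showed that in Arnold's situation \(U\) has infinitely many algebraic structures, obtained by replacing \(C\) with other elliptic curves~\cite{ad}. This raises a question which, as far as we know, has remained unanswered: can two of these compactifications be isomorphic? Equivalently, for which configurations does \(U\) have a holomorphic automorphism that is not algebraic?

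One type of example can be extracted from classical constructions. A unit in a cubic field with one real place acts linearly on a group \(G=\C^2/\Z^3\) and contracts it onto a real \(3\)-torus. This action is the basis of Inoue's surfaces~\cite{inoue}; see also~\cite{vallieres}. It descends to the resolution of \(G/\pm1\), an open analog of a Kummer surface. The linear origin of that map remains visible, since it has eight periodic curves and two invariant foliations.

In this paper we answer the question for all configurations, including those where no tubular neighborhood exists~\cite{ft}. Non-algebraic automorphisms occur for a countable dense set of configurations, and for a dense subset of these they have no periodic curves or foliations. They also show that the volume in the question of Koike and Uehara is zero for these configurations.

The idea is to choose the nine points so that a second compactification of \(U\) has the same periods as the first, up to scale. A Torelli theorem then identifies the two compact surfaces, and the identification restricts to an automorphism of \(U\). Here is a specific instance.

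\begin{enumerate}
\item Let \(\tau\) be the root of \(x^3-45x^2-1\) in the upper half plane, and take \(p_j=j/(\tau-1)\) for \(1\le j\le 9\).
\item Identify a punctured neighborhood of \(C\) with one end of a group \(G=\C^2/\Z^3\). This group has a linear automorphism \(A\) of determinant \(\tau\).
\item The curve \(C\) is attached to \(U\) by collapsing a circle \(v\in\Z^3\). Collapse the circle \(Av\) instead, to obtain a rational surface \(S'\supset U\).
\item There is an isomorphism \(S\to S'\) which matches the two elliptic curves. Let \(f\) be its restriction to \(U\).
\end{enumerate}

Our main results describe when this is possible and what the resulting maps look like.

\begin{theorem}
\label{main}
The surface \(U\) has a non-algebraic holomorphic automorphism if and only if \(\Q(\tau,p_1,\ldots,p_9)\) is a cubic number field. In that case the algebraic automorphisms form a normal subgroup of the holomorphic ones, with infinite cyclic quotient.
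\end{theorem}

\begin{theorem}
\label{dynamics}
Let \(f\) be a non-algebraic automorphism of \(U\). After possibly replacing \(f\) by its inverse, there is a compact, connected, invariant set \(J\subset U\) such that:
\begin{enumerate}
\item every forward orbit converges to \(J\), and \((U\setminus J)/\langle f\rangle\) is an Inoue surface;
\item \(S\setminus J\) is a holomorphic tubular neighborhood of \(C\), and the Hausdorff dimension of \(J\) lies strictly between \(2\) and \(4\);
\item the topological entropy of \(f|_J\) is the logarithm of a cubic Pisot unit;
\item if \(U\) contains no compact curve, then no positive iterate of \(f\) preserves a closed analytic curve or a (possibly singular) holomorphic foliation of \(U\).
\end{enumerate}
\end{theorem}

In the instance above \(U\) has no compact curve, and the entropy is the logarithm of the real root of \(x^3-45x^2-1\). By contrast, positive entropies of automorphisms of compact K\"ahler surfaces are logarithms of Salem numbers or quadratic units~\cite{mcmullen}.

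\section{Nine-point blow-ups and the Hopf transform}

We first collect some facts about periods, which go back to Looijenga~\cite{looijenga}; for a smooth cubic see~\cite[\S 3]{ku}. By a \emph{pair} \((S',C')\) we mean a smooth projective rational surface with a smooth anticanonical elliptic curve of self-intersection \(0\). It carries a \(2\)-form \(\Omega\) with a simple pole along \(C'\) and no zeros. The residue \(\eta\) is normalized so that the polar part of \(\Omega\) is \(\eta\wedge dw/(2\pi i w)\), where \(w\) is a local equation of \(C'\).

\begin{lemma}
\label{periods}
For any pair there is an exact sequence
\[
0\to H_1(C',\Z)\to H_2(S'\setminus C',\Z)\to C'^\perp\to 0,
\]
where \(C'^\perp\subset\Pic(S')\). If \(\xi\) maps to \(D\), then up to a universal sign and modulo the periods of \(\eta\), the integral \(\int_\xi\Omega\) is the Abel--Jacobi image of \(D|_{C'}\).
\end{lemma}

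\begin{proof}
The sequence comes from the Thom isomorphism. Its first map sends a loop to the tube above it, and the integral of \(\Omega\) on this tube is a period of \(\eta\). It is therefore enough to treat one lift of \(D\). Write \(D=D_1-D_2\) with smooth curves \(D_i\) transverse to \(C'\), and join the points of \(D_1\cap C'\) to those of \(D_2\cap C'\) by paths in \(C'\). Remove small discs around these points from the \(D_i\), and insert thin cylinders above the paths. The form \(\Omega\) vanishes on the \(D_i\), and as the radius shrinks its integral over the cylinders tends to the integral of \(\pm\eta\) over the paths.
\end{proof}

Now return to \((S,C)\). Let \(H,E_1,\ldots,E_9\) be the usual basis of \(\Pic(S)\), and scale \(\Omega\) so that \(\eta\) is the standard form on \(\C/\Gamma\). The surface \(U\) is simply connected, because a meridian of \(C\) normally generates \(\pi_1(U)\) and contracts in \(E_9\setminus C\).

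The boundary of a smooth tubular neighborhood of \(C\) is a \(3\)-torus. Let \(\Pi\cong\Z^3\) be its first homology and \(v\in\Pi\) the meridian. Its second homology \(\Lambda=\bigwedge^2\Pi\) is generated by the tubes \(v\wedge\Pi\) and a torus homologous to \(C\) in \(S\). Hence \(\Lambda\) embeds in \(H_2(U,\Z)\) as the radical of the intersection form, and the quotient \(C^\perp/\Z C\) is the negative definite lattice \(\mathsf E_8\). Put \(\per(\xi)=\int_\xi\Omega\) and \(s=p_1+\cdots+p_9\). By Lemma~\ref{periods},
\begin{align*}
P&:=\per(\Lambda)=\Gamma+\Z s,\\
Q&:=\per(H_2(U,\Z))=\Gamma+\textstyle\sum_{i,j}\Z(p_i-p_j)+\Z(p_1+p_2+p_3).
\end{align*}
Since \(s\) is not torsion, \(\per:\Lambda\to P\) is an isomorphism.

The normal bundle \(N\) of \(C\) has degree \(0\), so it is defined by a unitary character \(\chi\) of \(\Gamma\), which has infinite order. We identify \(\Pi\) with the lattice
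\[
\{(\gamma,\theta)\in\Gamma\times\R : e^{2\pi i\theta}=\chi(\gamma)\}\subset\C\times\R,\qquad v=(0,1).
\]
Let \(G=\C^2/\Pi\), with coordinates \((z,\zeta)\). The function \(t=\operatorname{Im}\zeta\) is proper on \(G\), and we write \(G^{>h}=\{t>h\}\).

For any primitive \(u\in\Pi\) with \(\zeta(u)>0\), the functions
\begin{equation}
\label{coords}
x=z-\frac{z(u)}{\zeta(u)}\,\zeta,\qquad w=e^{2\pi i\zeta/\zeta(u)}
\end{equation}
identify \(G\) with the complement of the zero section in a unitary flat line bundle \(N_u\) over the elliptic curve \(C_u=\C/x(\Pi)\). The sets \(G^{>h}\) are the punctured disc bundles, and \(N_v=N\).

\begin{lemma}
\label{constant}
Every holomorphic function on \(G^{>h}\) is constant, and every holomorphic map \(G^{>h}\to G\) is affine.
\end{lemma}

\begin{proof}
Each line on which \(\zeta\) is constant has relatively compact image. By Liouville's theorem a holomorphic function depends only on \(\zeta\). It is invariant under the dense subgroup \(\zeta(\Pi)\subset\R\), and so it is constant. For the second claim, apply this to the entries of the differential.
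\end{proof}

\begin{proposition}[Arnold~{\cite[\S 4.3]{arnold}}]
\label{arnoldthm}
Suppose that \(\dist(ns,\Gamma)\geq\epsilon n^{-d}\) for some \(\epsilon,d>0\) and all \(n\geq1\). Then the identity of \(C\) extends to a biholomorphism \(\Phi\) from a neighborhood of the zero section of \(N\) to a neighborhood of \(C\) in \(S\).
\end{proposition}

In this situation \(\Phi^*\Omega=dz\wedge d\zeta\), by Lemma~\ref{constant} and a comparison of residues. Given \(u\) as above, we may use \(\Phi\) to glue \(U\) to a disc bundle in \(N_u\). The result is a compact complex surface \(S_u=U\cup C_u\), the \emph{Hopf transform} of Abasheva and D\'eev.

\begin{lemma}[\cite{ad}]
\label{hopf}
\((S_u,C_u)\) is a pair, and \(\Omega\) has a simple pole along \(C_u\).
\end{lemma}

\begin{proof}
In the coordinates~\eqref{coords} we have \(\Omega=\zeta(u)\,dx\wedge dw/(2\pi iw)\). Thus \(C_u\) is anticanonical, and all plurigenera of \(S_u\) vanish. The surface is simply connected because \(U\) is. It is therefore K\"ahler, projective because \(p_g=0\), and rational by Castelnuovo's criterion~\cite{bhpv}.
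\end{proof}

\begin{definition}
The configuration is \emph{cubic} if \(F=\Q(\tau,p_1,\ldots,p_9)\) has degree \(3\) over \(\Q\).
\end{definition}

Such a field has one real embedding, written \(\beta\mapsto\beta'\), and the norm of \(\beta\) is \(\beta'|\beta|^2\). By Dirichlet's theorem its units of norm \(1\) form an infinite cyclic group. Among them only \(1\) has absolute value \(1\).

Proposition~\ref{arnoldthm} applies to every cubic configuration. Indeed, let \(\beta\) be the difference between \(ns\) and a nearest point of \(\Gamma\). This is a nonzero element of \(F\) with bounded denominator, and \(\beta'=O(n)\). Its norm is bounded away from \(0\), so \(|\beta|\geq\epsilon n^{-1/2}\).

The next lemma shows how cubic fields enter.

\begin{lemma}
\label{multiplier}
Suppose that \(f\) is an automorphism of \(U\) with \(f^*\Omega=c\,\Omega\) for a constant \(c\). Then either \(c=1\) and \(f\) acts trivially on \(\Pi\), or the configuration is cubic and \(c\neq1\) is a unit of \(F\) of norm \(1\).
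\end{lemma}

\begin{proof}
The map \(f\) preserves the orientation and the unique end of \(U\), so it acts on \(\Pi\) by some \(L\in\SL(\Pi)\). Since \(\per\circ f_*=c\per\), multiplication by \(c\) on \(P\) corresponds to \(\bigwedge^2L\) and has determinant \(1\). The \(3\)-dimensional \(\Q\)-vector space \(\Q P\) is a vector space over \(\Q(c)\), so \(c\) has degree \(1\) or \(3\). In the first case \(c^3=1\), so that \(c=1\) and \(L=1\).

In the second case \(c\) is a unit of norm \(1\) and is not a root of unity. Also \(\Q P=\Q(c)\), because \(1\in P\). The isometry induced by \(f\) on \(\mathsf E_8\) has some finite order \(k\), and then \((c^k-1)Q\subset P\). Hence \(Q\subset\Q(c)\), and the configuration is cubic.
\end{proof}

\section{The attracting set}

We study the dynamics first, and postpone the construction to \S\ref{existence}.

\begin{theorem}
\label{contracting}
Suppose that the configuration is cubic, and that \(f\) is an automorphism of \(U\) with \(f^*\Omega=c\,\Omega\) and \(|c|<1\). Then statements (1)--(4) of Theorem~\ref{dynamics} hold, and the entropy is \(\log\lambda\), where \(\lambda=c'=|c|^{-2}\).
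\end{theorem}

\begin{proof}
By Lemma~\ref{constant}, \(\Phi^{-1}f\Phi\) is affine on \(G^{>h}\) for large \(h\). Its linear part \(A\) acts on \(\Pi\) with determinant \(1\). In particular it preserves \(\C\times\R\), and so
\[
A(z,\zeta)=(bz+e\zeta,\ a\zeta),\qquad a|b|^2=1,\qquad ab=c.
\]
Thus \(a=\lambda^{-1}\) and \(|b|=\lambda^{1/2}\). None of the eigenvalues \(a,b,\bar b\) of \(A\) on \(\Pi\) is \(\pm1\), so its characteristic polynomial is irreducible and \(b\notin\R\). We move the origin of \(\C^2\) to the fixed point of a lift of the affine map, and add a multiple of \(\zeta\) to \(z\). We may then assume that \(e=0\) and that \(f\Phi=\Phi A\) for large \(t\).

The formula \(\Phi=f^n\Phi A^{-n}\) now extends \(\Phi\) to an open embedding \(G^{>0}\to U\). For \(r>0\) put
\[
U_r=U\setminus\Phi(G^{>r}),\qquad J=U\setminus\Phi(G^{>0})=\bigcap_{r>0}U_r.
\]
For large \(r\), the set \(U_r\) is a compact connected manifold with boundary \(\Phi(\{t=r\})\), and it is a deformation retract of \(U\). Since \(f(U_r)=U_{r/\lambda}\), the same holds for all \(r>0\). Hence \(J\) is compact and connected. Extending \(t\) by zero on \(J\) gives a continuous exhaustion of \(U\) with \(t\circ f=t/\lambda\), so all forward orbits converge to \(J\). The quotient \(G^{>0}/\langle A\rangle\) is by definition an Inoue surface of type \(S_M\)~\cite{inoue}. This proves (1), and identifies \(S\setminus J\) with a disc bundle in \(N\).

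For the dimension, fix a K\"ahler form \(\omega\) on \(S\) and a Lipschitz constant \(M>1\) for \(f^{-1}\) on \(U_1\). If \(\lambda^{-n}<t(p)\leq\lambda^{1-n}\) with \(n\geq1\), then the backward orbit of \(p\) first leaves \(U_1\) at time \(n\). Consequently \(M^n\dist(p,J)\geq\dist(J,S\setminus U_1)>0\), and on \(U_1\) we obtain
\[
t=O\bigl(\dist(\cdot,J)^\alpha\bigr),\qquad \alpha=\log\lambda/\log M .
\]
The volume of \(U_r\) with respect to \(\Omega\wedge\bar\Omega\) is \(O(r)\), since \(f\) divides volumes by \(\lambda\). The \(r\)-neighborhood of \(J\) thus has volume \(O(r^\alpha)\), and \(\dim_HJ\leq4-\alpha\).

The function \(t\) is continuous, nonnegative, and pluriharmonic where it is positive, so it is plurisubharmonic. It is not pluriharmonic, as it attains its minimum. Therefore \(dd^ct\wedge\omega\) is a nonzero positive measure supported on \(J\). Integrating by parts against a cutoff function shows that it gives mass \(O(r^{2+\alpha})\) to a ball of radius \(r\) centered on \(J\). Hence \(\dim_HJ\geq2+\alpha\), which completes (2). Statement (3) is Proposition~\ref{entropy} below.

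Suppose now that \(U\) has no compact curve, and fix \(k\geq1\). The Inoue surface \(G^{>0}/\langle A^k\rangle\) contains no curves~\cite{inoue}. A closed analytic curve invariant under \(f^k\) must therefore lie in \(J\) and be compact, so there is none.

Let \(\mathcal F\) be a foliation invariant under \(f^k\). On \(G^{>0}\) its slope \(m=dz/d\zeta\) is meromorphic or identically \(\infty\), and \(m\circ A^k=(b/a)^km\). If \(m\) is not identically \(0\) or \(\infty\), then its divisor is invariant and hence empty. Lemma~\ref{constant} makes \(m\) a nonzero constant, contradicting \(|b/a|>1\). So \(\mathcal F\) is generated on \(G^{>0}\) by \(\partial_z\) or \(\partial_\zeta\).

Neither direction is proportional to \(v\). Otherwise \(v\) would be an eigenvector of \(A\), with eigenvalue \(a\) because \(\zeta(v)\neq0\), whereas \(a\) is irrational. By~\eqref{coords}, the generating vector field extends across \(C\), is tangent to \(C\), and has no zeros there. Thus \(\mathcal F\) extends to a foliation of \(S\) which is regular along the leaf \(C\), and its canonical bundle \(K_{\mathcal F}\) is trivial on \(C\).

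Every other curve in \(S\) meets \(C\), so \(\mathcal F\) has no other invariant algebraic curve. By Miyaoka's theorem, a foliation of a projective surface whose canonical bundle is not pseudoeffective has rational curves as its general leaves~\cite[Chapter 7]{brunellabook}. Hence \(K_{\mathcal F}\) is pseudoeffective. Both parts of its Zariski decomposition are orthogonal to the nef class \(C\). The negative part is then zero, and the Hodge index theorem gives \(K_{\mathcal F}=jC\). Since \(N\) is not torsion, \(j=0\). Now \(\mathcal F\) is generated by a global vector field, which descends to a vector field on \(\P^2\) tangent to a smooth cubic. This is impossible, because a smooth cubic has only finitely many projective automorphisms.
\end{proof}

The theorems of Gromov and Yomdin do not apply directly to the noncompact surface \(U\), but their conclusion persists. The cutoff estimate in the next proof is of the kind used by Bedford and Smillie for H\'enon maps~\cite{bs}.

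\begin{proposition}
\label{entropy}
The topological entropy of \(f|_J\) is \(\log\lambda\).
\end{proposition}

\begin{proof}
The eigenvalues of \(f_*\) on \(\Lambda\) are \(c,\bar c,\lambda\), and those on \(\mathsf E_8\) are roots of unity. The spectral radius on \(H_2(U,\R)\) is therefore \(\lambda\).

Let \(Z\) be the double of \(U_2\). Choose a smooth folding map \(\pi:Z\to U_2\) which is the identity on the first copy of \(U_1\). Take \(k\) with \(\lambda^k\geq2\), and consider the smooth map \(g=f^k\circ\pi:Z\to U_1\subset Z\). We have \(\bigcap_ng^n(Z)=J\), so \(g\) has the same entropy as \(f^k|_J\). Since \(\pi|_{U_1}\) is a homotopy equivalence, \(H_2(U_1,\R)\) injects into \(H_2(Z,\R)\), and \(g_*\) has the eigenvalue \(\lambda^k\). Yomdin's theorem~\cite{yomdin} bounds the entropy of a \(C^\infty\) self-map of a closed manifold from below by the logarithm of its spectral radius on homology. This gives the lower bound.

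For the upper bound, choose a smooth real function \(\psi\) supported in \(U_2\) and equal to \(1\) on \(U_1\). Set
\[
R_n=(f^n)_*(\psi^2\omega),\qquad m_n=\int R_n\wedge\omega=\int\psi^2\,\omega\wedge f^{n*}\omega .
\]
Let \(\sigma\) be a smooth \(1\)-form on \(U\). Since \(f^n(U_2)\subset U_2\), the form \(|f^{n*}\sigma|^2\omega^2\) is bounded on \(U_2\) by a fixed multiple of \(\omega\wedge f^{n*}\omega\). Stokes' theorem and the Cauchy--Schwarz inequality give
\[
\Bigl|\int R_n\wedge d\sigma\Bigr|=\Bigl|\int2\psi\,d\psi\wedge\omega\wedge f^{n*}\sigma\Bigr|=O(m_n^{1/2}).
\]

The class of \(\omega\) in \(H^2(U,\R)\) is nonzero, because \(U\) contains a torus homologous to \(C\). Complete \(\omega_1=\omega\) to a basis of closed forms \(\omega_i\), and write \(f^*\omega_i=\sum_jB_{ij}\omega_j+d\sigma_i\). The vectors \(y_n=(\int R_n\wedge\omega_i)_i\) then satisfy
\[
y_{n+1}=By_n+O(\|y_n\|^{1/2}).
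\]
Given \(\epsilon>0\), choose a norm with \(\|B\|\leq\lambda+\epsilon\). Then \(\|y_{n+1}\|\leq(\lambda+2\epsilon)\|y_n\|+O(1)\), and it follows that \(\limsup m_n^{1/n}\leq\lambda\).

We finish with Gromov's argument~\cite{gromov}. Let \(Y_n\subset S^n\) be the set of orbit segments \((p,f(p),\ldots,f^{n-1}(p))\) with \(t(p)<1\). As \(f\) is injective and maps \(U_1\) into itself,
\[
\operatorname{vol}(Y_n)=\frac12\sum_{0\leq i,j<n}\int_{U_1}f^{i*}\omega\wedge f^{j*}\omega\leq n^2\max_{j<n}m_j .
\]
Fix \(\epsilon<\dist(J,S\setminus U_1)\). An \((n,\epsilon)\)-separated subset of \(J\) gives disjoint balls of radius \(\epsilon/2\) in \(S^n\), and \(Y_n\) meets each in a closed analytic subset through its center. Lelong's inequality, as used in~\cite{gromov}, bounds the volume of each such piece from below independently of \(n\). The entropy is therefore at most \(\log\lambda\).
\end{proof}

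\section{The existence of non-algebraic automorphisms}
\label{existence}

We now construct the maps to which Theorem~\ref{contracting} applies.

\begin{theorem}
\label{exists}
Suppose that the configuration is cubic, and let \(c\in F\) be a unit of norm \(1\) with \((c-1)Q\subset P\). Then \(U\) has an automorphism \(f\) with \(f^*\Omega=c\,\Omega\).
\end{theorem}

There is always such a unit with \(|c|<1\). Indeed, \(P\) has rank \(3\), so \(m\mathcal O_FQ\subset P\) for some integer \(m>0\), and every unit has a positive power congruent to \(1\) modulo \(m\).

The proof needs a Torelli theorem. Results of this type are classical~\cite{looijenga}, and we prove the version required here.

\begin{lemma}
\label{torelli}
Let \((S',C')\) be a pair, \(\sigma:C\to C'\) an isomorphism, and \(\rho:C^\perp\to C'^\perp\) an isometry. Suppose that:
\begin{enumerate}
\item \(\rho(C)=C'\), and \(\rho\) maps the classes of \((-2)\)-curves onto the classes of \((-2)\)-curves;
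\item \(\rho(D)|_{C'}=\sigma_*(D|_C)\) for all \(D\in C^\perp\).
\end{enumerate}
Then there is an isomorphism \(S\to S'\) whose restriction to \(C\) is \(\sigma\) followed by a translation.
\end{lemma}

\begin{proof}
We have an orthogonal sum \(\Pic(S)=\langle C,E_9\rangle\oplus\mathsf E_8\). The orthogonal complement of \(\rho(\mathsf E_8)\) in \(\Pic(S')\) is unimodular of rank \(2\) and contains the primitive class \(C'\). It thus contains a class \(E'\) with \(E'\cdot C'=1\). By adjunction \(E'^2\) is odd, and after adding a multiple of \(C'\) it is \(-1\). Setting \(\rho(E_9)=E'\) extends \(\rho\) to an isometry of Picard groups.

Since \(-K_{S'}\) is nef, the negative curves on \(S'\) are \((-1)\)-curves and \((-2)\)-curves. Let \(E\) be a \((-1)\)-curve on \(S\). By Riemann--Roch \(\rho(E)\) is effective, so there is a negative curve \(R\) with \(\rho(E)\cdot R<0\). By (1), \(R\) is a \((-1)\)-curve. The class \(\rho(E)-R\) lies in \(C'^\perp\) and has nonnegative square, so it equals \(jC'\). Comparing the squares of \(\rho(E)\) and \(R+jC'\) gives \(j=0\). Thus \(\rho\) takes negative curves to negative curves.

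The exceptional locus of \(S\to\P^2\) is a disjoint union of chains, each consisting of a \((-1)\)-curve followed by some number of \((-2)\)-curves. Contracting the corresponding chains on \(S'\) produces a rational surface of Picard rank \(1\), which is \(\P^2\), and embeds \(C'\) as a cubic. This presents \(S'\) as the blow-up at nine points \(p_i'\) of \(C'\), with \(E_i'=\rho(E_i)\) and \(H'=\rho(H)\).

Compose \(\sigma\) with a translation so that \(\sigma(p_1)=p_1'\). Applying (2) to \(E_i-E_1\) and \(H-3E_1\) gives \(\sigma(p_i)=p_i'\) and \(\sigma_*(H|_C)=H'|_{C'}\). Hence \(\sigma\) extends to a projective transformation, which lifts to the blow-ups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exists}]
Multiplication by \(c\) preserves \(P\) and has determinant \(1\). Via \(\per\) it defines an element of \(\SL(\Lambda)\). Since \(\Pi\) has rank \(3\), this element is \(\bigwedge^2A\) for a unique \(A\in\SL(\Pi)\).

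Extend \(A\) to a real linear map of \(\C\times\R\). It multiplies \(dz\wedge d\zeta\) by \(c\), so it preserves the complex span of \(dz\) and \(d\zeta\), which consists of the linear forms dividing \(dz\wedge d\zeta\). Therefore \(A\) extends to a complex linear map \((z,\zeta)\mapsto(bz+e\zeta,a\zeta)\) with \(a\) real. We have \(a>0\), because \(a|b|^2=1\).

Let \(u=Av\), and form the pair \((S_u,C_u)\) of Lemma~\ref{hopf}. By~\eqref{coords}, \(A\) extends to an isomorphism \(N_v\to N_u\). Its restriction \(\sigma:C\to C_u\) to the zero sections pulls the residue \(\eta_u\) of \(\Omega\) back to \(c\,\eta\).

For \(\xi\in H_2(U,\Z)\), define
\[
\rho(\xi)=\xi+(\per|_\Lambda)^{-1}\bigl((c-1)\per(\xi)\bigr).
\]
This map equals \(\bigwedge^2A\) on the radical \(\Lambda\) and induces the identity on the quotient, so it is a bijective isometry. It satisfies \(\per\circ\rho=c\per\). Since it carries \(v\wedge\Pi\) to \(u\wedge\Pi\), Lemma~\ref{periods} shows that it descends to an isometry \(C^\perp\to C_u^\perp\) satisfying condition (2) of Lemma~\ref{torelli}.

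The class \(C\) goes to \(C_u\), because on \(\Lambda\) the map is induced by \(N_v\to N_u\). The \((-2)\)-curves of either surface are exactly the \((-2)\)-curves in \(U\), and their classes are fixed by \(\rho\) because their periods vanish. So condition (1) holds as well.

Lemma~\ref{torelli} now gives an isomorphism \(S\to S_u\) taking \(C\) to \(C_u\). Its restriction \(f\) is an automorphism of \(U\), and comparing residues gives \(f^*\Omega=c\,\Omega\).
\end{proof}

It remains to find configurations for which \(U\) has no compact curve.

\begin{lemma}
\label{nocurves}
Suppose that \(\delta\in\C\) has order \(45\) modulo \(P\), and that \(p_j\equiv j\delta \pmod P\) for \(1\leq j\leq8\). Then \(U\) contains no compact curve.
\end{lemma}

\begin{proof}
An irreducible compact curve \(D\subset U\) has trivial restriction to \(C\), and \(D^2\) is \(0\) or \(-2\). In the first case \(D\) is linearly equivalent to a positive multiple of \(C\), which is impossible as \(N\) is not torsion. In the second case, up to sign and a multiple of \(C\), its class is one of
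\[
E_i-E_j,\quad H-E_i-E_j-E_k,\quad 2H-\Sigma+E_i+E_j,\quad 3H-\Sigma-E_i,
\]
where \(\Sigma=E_1+\cdots+E_8\) and the indices are distinct and at most \(8\). Modulo \(P\), the restriction of such a class to \(C\) is \(\pm n\delta\) with \(1\leq n\leq44\), which is nonzero.
\end{proof}

For the configuration in the introduction, put \(\delta=1/(\tau-1)\). The equation \(\tau^3=45\tau^2+1\) gives
\[
s=45\delta=\tau^2-44\tau-44 .
\]
Thus \(s\) is not torsion, \(P=\Z[\tau]\), and \(Q=\Gamma+\Z\delta\). The element \(\delta\) has order \(45\) modulo \(P=\Gamma+45\Z\delta\), so Lemma~\ref{nocurves} applies. Finally, \(\tau\) is a unit of norm \(1\) with \(|\tau|<1\) and \((\tau-1)Q\subset P\). We may therefore take \(c=\tau\) in Theorem~\ref{exists}.

\begin{remark}
Such examples are dense in the space of all configurations. Choose any cubic \(\tau\) and any \(s\in\Q(\tau)\setminus\Q\Gamma\). The group \(P=\Gamma+\Z s\) is dense in \(\C\), since it contains the lattices \(c^n\Gamma\) for a suitable unit with \(|c|<1\). Take \(p_j\in j/45+P\) for \(j\leq8\), let \(p_9=s-p_1-\cdots-p_8\), and apply Lemma~\ref{nocurves} with \(\delta=1/45\).
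\end{remark}

\section{Arbitrary configurations}

To rule out any further automorphisms we cannot use Arnold's theorem, since a holomorphic tubular neighborhood need not exist~\cite{ft}. It is enough, however, to straighten the equation of \(C\). Neighborhoods on which this can be done were studied by Ueda~\cite{ueda}. They are closely tied to the semipositivity of \(-K_S\), for which see~\cite{brunella,cfstz}. We claim no novelty for the next lemma, and include a proof for completeness.

\begin{lemma}
\label{tube}
For some \(\epsilon>0\), the identity of \(C\) extends to a \(C^1\) diffeomorphism \(\Psi\) from \(\{|w|<\epsilon\}\subset N\) to a neighborhood \(W\) of \(C\), such that \(\Psi\) is holomorphic on each fiber and the multivalued function \(w\circ\Psi^{-1}\) is holomorphic.
\end{lemma}

\begin{proof}
Embed \(S\) in a projective space with a Fubini--Study metric. For \(x\in C\), the affine chart centered at \(x\) is a Hermitian vector space, and orthogonal projection maps a neighborhood of \(x\) in \(S\) biholomorphically into \(T_xS\). Restrict the inverse map to \((T_xC)^\perp\cong N_x\). This gives a smooth tubular neighborhood \(\Psi_0\), holomorphic on each fiber and inducing the identity on \(N\). Denote the flat coordinates on its source by \((x,y)\).

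Near a point of \(C\), choose holomorphic coordinates \((X,Y)\) on \(S\) with \(2\pi i\Omega=dX\wedge dY/Y\), such that \(X\) restricts to \(x\) on \(C\) and \(dY\) induces \(y\) on \(N\). Then \(X\circ\Psi_0=x+O(y)\) and \(Y\circ\Psi_0=ye^{O(y)}\), where the error terms are smooth and holomorphic in \(y\). It follows that
\[
2\pi i\,\Psi_0^*\Omega-dx\wedge dy/y
\]
is a smooth closed form in \(dx,d\bar x,dy\), with coefficients holomorphic in \(y\), whose pullback to \(C\) is zero. Radial integration in the fibers writes it as \(d(g_1\,dx+g_2\,d\bar x)\). Here \(g_j=\sum_{n\geq1}g_{j,n}(x)y^n\) is a smooth function on a closed disc bundle \(\{|y|\leq r\}\).

Consider the functions on \(\{|w|\leq\epsilon\}\subset N\) of the form
\[
\phi=\sum_{n\geq1}\sum_k\phi_{n,k}\,e^{i\operatorname{Re}(\bar kx)}w^n,\qquad
\|\phi\|=\sum_{n,k}|\phi_{n,k}|(1+|k|)\epsilon^n<\infty .
\]
For each \(n\) the frequency \(k\) runs over the translate of the dual lattice determined by \(\chi^{-n}\), and \(k\neq0\) because \(\chi^n\neq1\). These functions form a Banach algebra. They are \(C^1\) for \(|w|<\epsilon\), and holomorphic in \(w\). Let \(\mathcal B\) be the operator which multiplies \(\phi_{n,k}\) by \(\bar k/k\). It is an isometry, and \(\partial_{\bar x}\mathcal B=\partial_x\).

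Cauchy's estimates for the first four \(x\)-derivatives of \(g_j\) give \(\|g_{j,n}w^n\|=O((\epsilon/r)^n)\). For small \(\epsilon\), the map
\[
\phi\mapsto\tilde g_1-\mathcal B\tilde g_2,\qquad \tilde g_j=g_j(x,we^\phi)=\sum_{n\geq1}g_{j,n}w^ne^{n\phi},
\]
is therefore a contraction of the closed unit ball. Let \(\phi\) be its fixed point, and set \(\Psi(x,w)=\Psi_0(x,we^\phi)\). After shrinking \(\epsilon\) this is a \(C^1\) diffeomorphism, holomorphic on the fibers.

For fixed \(w\neq0\), the pullback of \(2\pi i\Omega\) by \(\Psi(\cdot,w)\) is
\[
\bigl(\partial_x\tilde g_2-\partial_{\bar x}(\tilde g_1-\phi)\bigr)\,dx\wedge d\bar x=0 .
\]
A real surface on which \(\Omega\) vanishes has complex tangent planes. Thus \(w\circ\Psi^{-1}\) is constant on one family of complex curves and holomorphic on a transverse family, so it is holomorphic.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{dynamics}]
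Regard \(w\) as a holomorphic function on the \(\Gamma\)-cover \(\widetilde W\) of \(W\). Put \(d\zeta=dw/(2\pi iw)\), and define a vector field \(V\) on \(W\) by \(\iota_V\Omega=d\zeta\). It is holomorphic and nowhere zero, and it is complete because it is tangent to the compact level sets of \(|w|\). The fibers of \(w\) on \(\widetilde W\) are simply connected, so the flow of \(V\) acts simply transitively on each. Flowing from the disc \(\Psi(0,\cdot)\) gives holomorphic coordinates \((z,w)\) on \(\widetilde W\) in which \(V=\partial_z\). An element \(\gamma\in\Gamma\) acts by
\[
(z,w)\mapsto(z+e_\gamma(w),\ \chi(\gamma)w),
\]
with \(e_\gamma\) holomorphic on the disc. As in Lemma~\ref{constant}, holomorphic functions on the punctured neighborhoods \(\{0<|w|<r\}\) are constant. In particular every automorphism \(f\) of \(U\) satisfies \(f^*\Omega=c(f)\,\Omega\) for a constant \(c(f)\).

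We claim that \(f\) is algebraic if and only if \(c(f)=1\). If \(f\) is algebraic, then neither \(f\) nor \(f^{-1}\) contracts a curve of \(S\), since \(C\) is not rational. So \(f\) extends to an automorphism of \((S,C)\). Taking residues shows that \(|c(f)|=1\), and then \(c(f)=1\) by Lemma~\ref{multiplier}.

Conversely, suppose that \(c(f)=1\), so that \(f\) acts trivially on \(\Pi\). Near \(C\) the holomorphic function \((f^*d\zeta)(V)\) is constant. It must be zero, because \(\log|w\circ f|\) is bounded on each orbit of \(V\). Hence \(f^*d\zeta\) is a holomorphic, and so a constant, multiple of \(d\zeta\). Integrating over \(v\) shows that \(f^*d\zeta=d\zeta\), and it follows that \(f\) preserves \(V\).

Near \(C\), the map \(f\) therefore lifts to \((z,w)\mapsto(z+g(w),\kappa w)\), where \(\kappa\neq0\) is constant and \(g\) is holomorphic on a punctured disc. This lift commutes with \(\Gamma\), which gives
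\[
g(\chi(\gamma)w)-g(w)=e_\gamma(\kappa w)-e_\gamma(w).
\]
The right side is holomorphic at \(0\), and no nonzero power of \(\chi\) is trivial. All the negative Laurent coefficients of \(g\) must vanish. Thus \(f\) extends across \(C\), as does its inverse, and \(f\) is algebraic. This proves the claim.

If the configuration is not cubic, then \(c(f)=1\) for all \(f\) by Lemma~\ref{multiplier}. If it is cubic, the homomorphism \(f\mapsto c(f)\) takes values in the infinite cyclic group of units of norm \(1\), and it is nontrivial by Theorem~\ref{exists}. This proves Theorem~\ref{main}. For a non-algebraic \(f\) we have \(|c(f)|\neq1\), so Theorem~\ref{contracting} applies to \(f\) or its inverse and gives Theorem~\ref{dynamics}.
\end{proof}

We have not determined the finer dynamics on \(J\). In the linear model on \(G\), the attracting set is a torus on which the map is Anosov. Our arguments do not exclude the possibility that for other configurations \(J\) contains attracting periodic orbits.

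\begin{question}
Suppose that \(U\) has no compact curve. Can \(f\) have an orbit which is dense in \(J\)?
\end{question}

\begin{thebibliography}{99}

\bibitem{ad}
A. Abasheva and R. D\'eev, \emph{Complex surfaces with many algebraic structures}, Int. Math. Res. Not. IMRN (2024), no. 9, 7379--7400.

\bibitem{arnold}
V. I. Arnold, \emph{Bifurcations of invariant manifolds of differential equations, and normal forms of neighborhoods of elliptic curves}, Funkcional. Anal. i Prilo\v{z}en. \textbf{10} (1976), no. 4, 1--12.

\bibitem{bhpv}
W. Barth, K. Hulek, C. Peters, and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{bs}
E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of \(\C^2\). III}, Math. Ann. \textbf{294} (1992), 395--420.

\bibitem{brunella}
M. Brunella, \emph{On K\"ahler surfaces with semipositive Ricci curvature}, Riv. Mat. Univ. Parma \textbf{1} (2010), 441--450.

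\bibitem{brunellabook}
M. Brunella, \emph{Birational geometry of foliations}, IMPA Monographs 1, Springer, 2015.

\bibitem{cfstz}
Y. Chen, S. Filip, S. Sun, V. Tosatti, and J. Zhang, \emph{Compact K\"ahler surfaces with semipositive anticanonical bundle}, arXiv:2609.26716.

\bibitem{ft}
S. Filip and V. Tosatti, \emph{Nonlinearizable embeddings of elliptic curves in rational surfaces}, arXiv:2605.04160.

\bibitem{gromov}
M. Gromov, \emph{On the entropy of holomorphic maps}, Enseign. Math. \textbf{49} (2003), 217--235.

\bibitem{inoue}
M. Inoue, \emph{On surfaces of class \(\mathrm{VII}_0\)}, Invent. Math. \textbf{24} (1974), 269--310.

\bibitem{ku}
T. Koike and T. Uehara, \emph{A gluing construction of K3 surfaces}, arXiv:1903.01444.

\bibitem{looijenga}
E. Looijenga, \emph{Rational surfaces with an anticanonical cycle}, Ann. of Math. \textbf{114} (1981), 267--322.

\bibitem{mcmullen}
C. McMullen, \emph{Dynamics on K3 surfaces: Salem numbers and Siegel disks}, J. Reine Angew. Math. \textbf{545} (2002), 201--233.

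\bibitem{ueda}
T. Ueda, \emph{On the neighborhood of a compact complex curve with topologically trivial normal bundle}, J. Math. Kyoto Univ. \textbf{22} (1982/83), 583--607.

\bibitem{vallieres}
D. Valli\`eres, \emph{Connected abelian complex Lie groups and number fields}, J. Th\'eor. Nombres Bordeaux \textbf{24} (2012), 201--229.

\bibitem{yomdin}
Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. \textbf{57} (1987), 285--300.

\end{thebibliography}

\end{document}
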